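\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\begin{document}
\title{A higher Chern class version of the Bogomolov inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the discriminant $\delta$ of a Mumford semistable vector bundle of rank $r$ on a smooth projective variety controls its higher Chern classes. The degree of the $k$-th normalised Chern character is $O((\delta+r)^{k-1})$, and the exponent is optimal for every $k\geq2$ on every complex projective manifold. We deduce this from an effective boundedness theorem: the Castelnuovo-Mumford regularity of a normalised semistable bundle is at most linear in $\delta+r$, in every dimension and every characteristic. The classical arguments give an exponent that grows exponentially with the dimension. On projective space, a semistable bundle of slope at least $2\delta+\sqrt{2\delta}$ is globally generated, whatever the rank and the dimension. We also show that moduli spaces of stable bundles of fixed rank on a complex projective $n$-fold have dimension $O(\delta^{n-1})$, and that this exponent is optimal.
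\end{abstract}
\maketitle

\section{Introduction}\label{Introsec}
Let $X$ be a smooth projective variety of dimension $n\geq 2$ over an algebraically closed field, and let $H$ be a very ample divisor. Semistability always refers to the slope $\mu(E)=c_1(E)H^{n-1}/\rk(E)$. In characteristic zero, a semistable vector bundle $E$ of rank $r$ obeys the Bogomolov inequality \cite{bog}
$$\delta(E):=\frac{1}{2r}\big(2rc_2(E)-(r-1)c_1^2(E)\big)H^{n-2}\geq 0 .$$
What does stability say about the remaining Chern classes? This question led Pingali \cite{pin} to introduce the vector bundle Monge-Amp\`ere equation, in the hope that a new PDE or a finer stability condition would constrain them. Inequalities for $\ch_3$ have been pursued along both routes (see \cite{cxy} for the first and \cite{bmt,llpz} for the second). We show that, for vector bundles, Mumford semistability already gives inequalities in all degrees, and we find their exact order.

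We first remove the effect of twisting by line bundles.
\begin{definition}
The normalised Chern character of a rank-$r$ bundle $E$ is
$$\kappa(E)=\ch(E)\,e^{-c_1(E)/r}=r+\kappa_2(E)+\kappa_3(E)+\cdots .$$
Thus $\delta(E)=-\kappa_2(E)H^{n-2}$. We put $\delta^+=\max(\delta,0)$. Fix line bundles whose classes form a basis of $N^1(X)_{\mathbb{R}}$. We call $E$ normalised if $c_1(E)/r$ lies in the closed parallelepiped spanned by these classes.
\end{definition}
Every bundle has a twist that is normalised, and twisting does not change $\kappa$. The fundamental qualitative result is the following \cite{mar,langer}.
\begin{theorem}[Maruyama, Langer]\label{ML}
The normalised semistable vector bundles on $X$ of a given rank and with $\delta$ bounded above form a bounded family.
\end{theorem}
Hence the Chern numbers and the Castelnuovo-Mumford regularity are bounded by \emph{some} function of $r$ and $\delta$. For $c_3$ the right function is known in several cases. For instance, a stable rank-$3$ bundle on $\mathbb{CP}^3$ with $c_1=0$ satisfies $|c_3|\leq c_2^2-c_2$ \cite{ehv} (see also \cite{sch,har,ver}). In arbitrary dimension there are the polynomial bounds of Elencwajg-Forster \cite{ef} and Bertone-Roggero \cite{br} on $\PP^n$. They rest on Mumford's induction on hyperplane sections \cite{mum}, in which the bound is roughly squared at each step. The resulting power of $\delta$ is exponential in $n$. As far as we know, no better general bound was available.

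Our main result is the following inequality (proved in Section \ref{generalsection}).
\begin{theorem}\label{mainthm}
Let $2\leq k\leq n$.
\begin{enumerate}
\item There is a constant $C$, depending only on $(X,H)$, such that every semistable vector bundle $E$ of any rank $r$ satisfies
\begin{gather}
|\kappa_k(E)H^{n-k}|\leq C\,(\delta^+(E)+r)^{k-1}.\label{mainineq}
\end{gather}
\item Suppose the ground field is $\mathbb{C}$. Fix $r$ and a polynomial $P$ in $\kappa_2,\ldots,\kappa_k$ that is homogeneous of weight $k$. There is a constant $C=C(X,H,r,P)$ such that every semistable vector bundle $E$ of rank $r$ satisfies
\begin{gather}
|P(E)H^{n-k}|\leq C\,\delta(E)^{k-1}.\label{allchern}
\end{gather}
\end{enumerate}
\end{theorem}
When $c_1=0$, inequality \eqref{allchern} includes $|c_kH^{n-k}|\leq C(c_2H^{n-2})^{k-1}$. It also has an analytic form. Let $\omega\in c_1(H)$ be a K\"ahler form and let $\Theta_0$ be the trace-free part of the curvature of a Hermitian-Einstein metric. Then $\delta$ is a fixed multiple of $\Vert\Theta_0\Vert_{L^2}^2$, and therefore
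$$\Big|\int_X \mathrm{tr}(i\Theta_0)^k\wedge\omega^{n-k}\Big|\leq C\,\Vert \Theta_0\Vert_{L^2}^{2k-2}.$$
This holds even though bubbling prevents the $L^2$ norm of $\Theta_0$ from controlling its $L^k$ norm for $k>2$.

Behind Theorem \ref{mainthm} lies an effective form of Theorem \ref{ML} with a linear bound. Recall that $E$ is $m$-regular if $H^i(X,E(m-i))=0$ for all $i>0$, and that $E(m)$ is then globally generated.
\begin{theorem}\label{boundedthm}
There is a constant $C$, depending only on $(X,H)$ and the chosen parallelepiped, such that the following hold for every normalised semistable vector bundle $E$ of any rank $r$.
\begin{enumerate}
\item \emph{Regularity} : $E$ is $m$-regular for every integer $m\geq C(\delta^+(E)+r)$.
\item \emph{Cohomology} : $h^i(X,E(m))\leq C(\delta^+(E)+r)^{n-1}$ for $0<i<n$ and all $m\in\mathbb{Z}$.
\item \emph{Moduli} : Over $\mathbb{C}$, if $E$ is stable, the moduli space of stable bundles has dimension at most $C(2r\delta(E)+r^2)^{n-1}$ at $E$.
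\end{enumerate}
\end{theorem}
Both theorems are deduced from a statement on projective space that has explicit constants and needs no stability hypothesis. On $\PP^n$ we regard $\ch_k$ as a rational number.
\begin{definition}
Let $E$ be a vector bundle of rank $r$ on $\PP^n$. Let $\lambda=(\lambda_1\geq\cdots\geq\lambda_r)$ be the list of slopes of its Harder-Narasimhan factors, each repeated as often as the rank of the factor. The energy of $E$ is
$$\eps(E)=|\lambda|^2-\ch_2(E),\qquad |\lambda|^2=\textstyle\sum\lambda_i^2 .$$
\end{definition}
For a semistable bundle with $c_1=0$ the energy is $c_2$.
\begin{theorem}\label{Pnthm}
Let $E$ be any vector bundle on $\PP^n$, $n\geq2$. Then $\eps=\eps(E)\geq0$ and the following hold.
\begin{enumerate}
\item \emph{Global generation} : $E(m)$ is globally generated for $m\geq 3\eps+2\sqrt{\eps}$. If $E$ is semistable, then $\delta(E)\geq 0$, and $E$ is globally generated whenever
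\begin{gather}
\mu(E)\geq 2\delta(E)+\sqrt{2\delta(E)}.\label{ggcriterion}
\end{gather}
\item \emph{Regularity} : $E$ is $m$-regular for $m\geq (6n+1)\eps$.
\item \emph{Cohomology} : $h^i(E(m))\leq 3\eps\,(13n\eps)^{n-2}$ for $0<i<n$ and all $m$.
\item \emph{Chern class inequality} : $|\ch_k(E)|\leq(36k\eps)^{k-1}$ for $2\leq k\leq n$.
\end{enumerate}
\end{theorem}
The rank does not appear in any of these bounds, and the dimension does not appear in (1) or (4). Over $\mathbb{C}$, condition \eqref{ggcriterion} is in particular a numerical criterion for $E(1)$ to carry a Griffiths positive metric.

We do not claim that the constants are optimal. The exponents are, as we show in Section \ref{specialcasessection}.
\begin{theorem}\label{sharpthm}
Suppose the ground field is $\mathbb{C}$ and put $d=H^n$. For every $m\geq 2$ there is a stable vector bundle $E_m$ of rank $n$ on $X$ with $c_1(E_m)=-H$, such that the following hold as $m\to\infty$.
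\begin{enumerate}
\item $\delta(E_m)\sim dm$, and $\kappa_k(E_m)H^{n-k}\sim-\dfrac{d\,m^{k-1}}{(k-1)!}$ for $2\leq k\leq n$.
\item $E_m(j)$ is not globally generated for $j<m$.
\item Both $h^1(E_m)$ and the dimension of the moduli space at $E_m$ are at least $c\,m^{n-1}$ for a constant $c>0$.
\end{enumerate}
\end{theorem}
Local freeness is essential. The regularity of a reflexive sheaf can grow like a power of the energy whose exponent is exponential in $n$ (Section \ref{reflexivesection}). So no argument that applies equally to reflexive sheaves, as the classical induction does, can prove Theorem \ref{Pnthm}. The situation is parallel to that of subschemes of $\PP^n$, whose regularity is linear in the degrees of the equations in the smooth case \cite{bel} and doubly exponential in general \cite{mm,bs}.

The new ingredient is a matrix factorisation (Proposition \ref{factorisation}). Through \emph{every} point of $\PP^n$ we find a line on which the splitting type of $E$ is controlled by the energy. We then extend the splitting of $E$ on this line to an isomorphism with a sum of line bundles outside a hypersurface. The hypersurface misses the given point, and its degree is computed exactly from $\ch_2(E)$ and the splitting type. This produces forms of degree $O(\eps)$, without common zeros, that annihilate the intermediate cohomology of $E$.

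Our results suggest two conjectures, which we leave open.

\smallskip
\emph{Inequality \eqref{allchern} holds on every compact K\"ahler manifold.}

\smallskip
\emph{If $E$ is a semistable bundle on $\PP^n$ with $c_1=0$, then $E(c_2)$ is globally generated.}

\section{A matrix factorisation}\label{factorisationsection}
In this section and the next, $E$ is a vector bundle of rank $r$ on $\PP^n$, $n\geq 2$, and the characteristic is arbitrary. For a line $\ell$ write
$$E|_\ell\simeq\bigoplus_{i=1}^r\OO_\ell(b_i),\qquad b=b(\ell)=(b_1\geq\cdots\geq b_r),$$
and put
\begin{gather}
\theta(\ell)=\tfrac12|b|^2-\ch_2(E).\label{deftheta}
\end{gather}

We use the following notation for the blow-up $\sigma:\tilde{\PP}\to\PP^n$ of a point. The exceptional divisor is $D$, and $\pi:\tilde{\PP}\to B=\PP^{n-1}$ is the projection from the point. It is a $\PP^1$-bundle of which $D$ is a section. We write $H$ for the pullback of the hyperplane class by $\sigma$, and $L=H-D$ for its pullback by $\pi$. If $\Gamma\subset B$ is a line, then $S=\pi^{-1}(\Gamma)$ is the blow-up of a plane. On $S$ we have
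$$H^2=H\cdot L=D\cdot L=1,\qquad L^2=0,\qquad D^2=-1,\qquad K_S\cdot L=-2 .$$

The first lemma is the classical count of jumping lines (cf.\ \cite{barth}).
\begin{lemma}\label{count}
Let $G$ be a torsion-free sheaf on $S$ that is trivial on the general fibre of $\pi:S\to\Gamma$. Then
$$\ch_2(G)=-\mathrm{length}\ R^1\pi_*G(-D)\leq 0.$$
\end{lemma}
\begin{proof}
The class $c_1(G)$ has degree zero on the fibres, so it is a multiple of $L$. Also $\chi(\OO_S(-D))=0$. The Riemann-Roch theorem gives
$$\chi(G(-D))=\ch_2(G)+c_1(G)\cdot\big(-\tfrac12K_S-D\big)+\rk(G)\chi(\OO_S(-D))=\ch_2(G).$$
On the general fibre $G(-D)$ has no cohomology. Hence the torsion-free sheaf $\pi_*G(-D)$ is zero and $R^1\pi_*G(-D)$ has finite length. That length is $-\chi(G(-D))$.
\end{proof}

\subsection{Lines through a point}
The Grauert-M\"ulich theorem controls $E$ on a general line. We need control on a general line through an arbitrary point. The proof below follows Langer's method of combining a pencil with a relative Harder-Narasimhan filtration \cite[Section 3]{langer}.
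\begin{definition}
A line $\ell$ is good for $E$ if its splitting type $b$ satisfies
\begin{gather}
|b-\lambda|^2\leq|\lambda|^2-2\ch_2(E).\label{good}
\end{gather}
\end{definition}
\begin{proposition}\label{goodlines}
For every point $x\in\PP^n$, the general line through $x$ is good.
\end{proposition}
\begin{proof}
Blow up $x$. On the generic fibre of $\pi$, write $\sigma^*E$ as $\bigoplus_{i=1}^s\OO(\beta_i)^{\oplus r_i}$ with $\beta_1>\cdots>\beta_s$. The splitting type $b$ of a general line through $x$ consists of the $\beta_i$ with multiplicities $r_i$. Let $F_i\subset\sigma^*E$ be the saturated subsheaf whose restriction to the generic fibre is $\bigoplus_{j\leq i}\OO(\beta_j)^{\oplus r_j}$. The quotients $G_i=F_i/F_{i-1}$ are torsion-free. Put $\mu_i=c_1(G_i)H^{n-1}/r_i$. Since $H^n=LH^{n-1}=1$,
$$c_1(G_i)=r_i\big(\beta_iH+(\mu_i-\beta_i)L\big).$$

Choose $\Gamma$ general. Then $S$ is a general complete intersection of members of the base-point-free system $|L|$. So the filtration restricts to a filtration of $\sigma^*E|_S$ with torsion-free quotients $G_i|_S$, and $c_1(G_i|_S)\cdot H=r_i\mu_i$. Lemma \ref{count} applies to $G_i(-\beta_iH)|_S$ and yields
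$$\ch_2(G_i|_S)-r_i\beta_i\mu_i+\tfrac12r_i\beta_i^2\leq0 .$$
Summing over $i$ we get
\begin{gather}
\ch_2(E)+\tfrac12|b|^2\leq\sum_{i=1}^s r_i\beta_i\mu_i.\label{summed}
\end{gather}

The subsheaf $\sigma_*F_i\subset E$ has degree $M_i=\sum_{j\leq i}r_j\mu_j$. Let $\Lambda_i$ be the sum of the first $\rk(F_i)$ entries of $\lambda$. Every subsheaf lies below the Harder-Narasimhan polygon, so $M_i\leq\Lambda_i$, with equality for $i=s$. Summation by parts gives
$$\langle b,\lambda\rangle-\sum_{i=1}^s r_i\beta_i\mu_i=\sum_{i=1}^{s-1}(\beta_i-\beta_{i+1})(\Lambda_i-M_i)\geq0 .$$
Together with \eqref{summed} this says that $|b|^2-2\langle b,\lambda\rangle\leq-2\ch_2(E)$, which is \eqref{good}.
\end{proof}

For a good line, $|b|^2\leq2|\lambda|^2+2|b-\lambda|^2\leq 4\eps$. In particular $\eps\geq 0$. Since $-\ch_2(E)\leq\eps$, every good line satisfies
\begin{gather}
|b|^2\leq4\eps,\qquad \theta(\ell)\leq3\eps.\label{goodbounds}
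\end{gather}
If $E$ is semistable, then $\lambda=(\mu,\ldots,\mu)$ and the right-hand side of \eqref{good} is $2\delta$. So $\delta\geq0$. Moreover $\sum b_i=r\mu$, whence $|b|^2=|b-\lambda|^2+|\lambda|^2$. In this case a good line satisfies
\begin{gather}
b_r\geq\mu-\sqrt{2\delta},\qquad\theta(\ell)=\delta+\tfrac12|b-\lambda|^2\leq2\delta.\label{ssbounds}
\end{gather}

\subsection{Extending a splitting away from a line}
\begin{proposition}\label{factorisation}
Let $\ell$ be any line, let $p\in\ell$, and put $\theta=\theta(\ell)$ and $A=\bigoplus_i\OO_{\PP^n}(b_i)$, where $b=b(\ell)$. Then $\theta$ is a non-negative integer. There exist homomorphisms
$$\alpha:A(-\theta)\to E,\qquad\beta:E\to A(\theta)$$
and a form $g$ of degree $2\theta$ without zeros on $\ell\setminus\{p\}$, such that
$$\beta\alpha=g\cdot Id,\qquad\alpha\beta=g\cdot Id .$$
\end{proposition}
Here a homomorphism and its twists are denoted by the same letter. The proof modifies $E$ so that $\ell$ ceases to be a jumping line, and then uses the equation of the divisor of jumping lines as a common denominator. Determinantal divisors of this kind go back to Barth \cite{barth} and, on curves of higher genus, to Faltings \cite{faltings}. The inequality $\theta\geq0$ is known \cite{ef,br}.
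\begin{proof}
\emph{Step 1 : A modification of $E$.} Choose a frame $v_1,\ldots,v_r$ of $E$ on a neighbourhood $U$ of $p$ such that $v_i|_{\ell\cap U}$ generates the summand $\OO_\ell(b_i)$. Blow up $p$. Define a vector bundle $E'$ on $\tilde{\PP}$ by
$$E'=\sigma^*E\ \text{ on }\tilde{\PP}\setminus D,\qquad E'=\bigoplus_i\OO(-b_iD)\,\sigma^*v_i\ \text{ on }\sigma^{-1}(U).$$
It has three properties.
\begin{enumerate}
\item[(a)] On the fibre of $\pi$ over $[\ell]\in B$, which is the strict transform of $\ell$, it is $\bigoplus\OO_\ell(b_i)(-b_ip)$. So it is trivial there.
\item[(b)] Identify $D$ with $B$. Since $\OO(-D)|_D=\OO_B(1)$, we have $E'|_D= A_B:=\bigoplus\OO_B(b_i)$.
\item[(c)] On every surface $S=\pi^{-1}(\Gamma)$ we have $\ch_2(E'|_S)=-\theta$.
\end{enumerate}
To see (c), note that for large $N$ both $E'$ and $\sigma^*E$ contain $\sigma^*E(-ND)$. The quotients are $\bigoplus\OO(-b_iD)/\OO(-ND)$ and $(\OO/\OO(-ND))^{\oplus r}$. Hence $\ch(E')=\sigma^*\ch(E)+\sum(e^{-b_iD}-1)$, and (c) follows from $D^2=-1$ on $S$.

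\emph{Step 2 : The denominator.} Put $T=R^1\pi_*E'(-D)$. Locally on $B$, the cohomology of $E'(-D)$ along the fibres is computed, compatibly with base change, by a map $u:K^0\to K^1$ of free modules of finite rank. By (a) there is no cohomology on the fibre over $[\ell]$, and hence none on the general fibre. So $u$ is a square matrix whose determinant is not identically zero. It follows that $\pi_*E'(-D)=\ker u=0$ and $T=\mathrm{coker}\,u$.

The functions $\det u$ generate the Fitting ideal of $T$. They therefore define an effective divisor $\{f=0\}$ on $B$, where $f$ is a form with $f([\ell])\neq0$. By Cramer's rule $f$ annihilates $T$. To find the degree of $f$, choose a line $\Gamma$ through $[\ell]$. The degree is the length of $T|_\Gamma=R^1\pi_*(E'(-D)|_S)$, and this is $\theta$ by Lemma \ref{count} and (c). In particular $\theta$ is a non-negative integer.

\emph{Step 3 : The two maps.} Restriction to $D$ gives an exact sequence
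$$0\to\pi_*E'\to A_B\to T .$$
As $fT=0$, the map $f:A_B(-\theta)\to A_B$ has its image in $\pi_*E'$. By adjunction we obtain
$$\alpha':\pi^*(A_B(-\theta))\to E',\qquad\alpha'|_D=f\cdot Id .$$
So far we have used only (a), (b) and (c). The dual of $E'$ has these properties too, with $A_B^*$ in place of $A_B$. Applying the same argument to it and transposing, we obtain a form $f'$ of degree $\theta$ with $f'([\ell])\neq0$ and
$$\beta':E'\to\pi^*(A_B(\theta)),\qquad\beta'|_D=f'\cdot Id .$$
The composite $\beta'\alpha'$ is a homomorphism between bundles pulled back from $B$. Since $\pi_*\OO=\OO_B$, it is itself pulled back from $B$, and so it is determined by its restriction to the section $D$. Thus $\beta'\alpha'=ff'\cdot Id$. All these bundles have rank $r$, so $\alpha'\beta'=ff'\cdot Id$ holds where $ff'\neq0$, and hence everywhere.

\emph{Step 4 : Return to $\PP^n$.} On $\tilde{\PP}\setminus D=\PP^n\setminus\{p\}$ we have $E'=E$ and $\pi^*\OO_B(1)=\OO(1)$. Since $n\geq2$, homomorphisms of vector bundles extend across $p$. So $\alpha'$, $\beta'$ and $\pi^*(ff')$ extend to $\alpha$, $\beta$ and $g$. The set $\ell\setminus\{p\}$ projects to $[\ell]$, where $ff'\neq0$.
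\end{proof}

\section{Consequences of the factorisation}\label{consequencessection}
We now prove Theorem \ref{Pnthm}. Let $t$ be the maximum of $\theta(\ell)$, and $w$ the maximum of the $|b_i(\ell)|$, over all good lines $\ell$. These are non-negative integers. By \eqref{goodbounds},
\begin{gather}
t\leq3\eps,\qquad w\leq w^2\leq4\eps.\label{tw}
\end{gather}
The bundles $E$ and $E^*$ have the same good lines and the same $\eps$, $t$ and $w$.

\subsection{Global generation and regularity}
Given $x\in\PP^n$, choose a good line $\ell$ through $x$ and a point $p\in\ell\setminus\{x\}$. The map $\alpha$ of Proposition \ref{factorisation} is then an isomorphism at $x$. Hence $E(m)$ is generated at $x$ by global sections as soon as $m+b_r-\theta\geq0$. In view of \eqref{goodbounds} and \eqref{ssbounds}, this proves part (1) of Theorem \ref{Pnthm}.

For regularity we use the principle, familiar from commutative algebra (see \cite{ns} for instance), that annihilators of cohomology force its vanishing in large degrees. The next lemma contains part (2).
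\begin{lemma}\label{regularity}
Let $\Pi\subset\PP^n$ be any linear subspace of dimension $j\geq1$. Then $E|_\Pi$ and $E^*|_\Pi$ are $R_j$-regular, where
$$R_j=w+(2j-1)t\leq(6j+1)\eps .$$
\end{lemma}
\begin{proof}
By symmetry it suffices to treat $E$. If $t=0$, the form $g$ is a non-zero constant, so $E\simeq A$, which is $w$-regular. Assume $t\geq1$.

Let $V$ be the set of forms $q$ of degree $2t$ for which $q:E(-2t)\to E$ factors through a finite direct sum of line bundles $\OO(c)$ with $c\geq-w-t$. It is a vector space. We claim that it has no base points. Given $x$, take $\ell$, $p$ as above and a form $h$ of degree $2t-2\theta$ with $h(x)\neq0$. Multiplication by $gh$ is the composite
$$E(-2t)\xrightarrow{\ h\ }E(-2\theta)\xrightarrow{\ \beta\ }A(-\theta)\xrightarrow{\ \alpha\ }E .$$
So $gh\in V$, and $gh$ does not vanish at $x$.

Choose general $q_1,\ldots,q_j\in V$. For $0\leq s\leq j$, the scheme $Z_s=\Pi\cap\{q_1=\cdots=q_s=0\}$ is a complete intersection of dimension $j-s$. Fix $1\leq i\leq j$ and $m\geq R_j-i$. For $0\leq s\leq j-i$ consider the exact sequence
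$$0\to E(m-2t)|_{Z_s}\xrightarrow{\ q_{s+1}\ }E(m)|_{Z_s}\to E(m)|_{Z_{s+1}}\to0 .$$
The map induced by $q_{s+1}$ on $H^i$ factors through a sum of groups $H^i(Z_s,\OO(m+c))$ with $m+c\geq2(j-1)t-i$. These groups vanish. If $i<j-s$, this is because complete intersections have no intermediate cohomology. If $i=j-s$, the group is dual to $H^0(Z_s,\OO(a))$, where
$$a=2ts-j-1-(m+c)\leq 2t(s-j+1)+i-j-1<0,$$
and a complete intersection of positive dimension has no sections of negative degree.

Therefore $H^i(E(m)|_{Z_s})\to H^i(E(m)|_{Z_{s+1}})$ is injective for $0\leq s\leq j-i$. Thus $H^i(\Pi,E(m))$ embeds in $H^i(E(m)|_{Z_{j-i+1}})$, which is zero because $Z_{j-i+1}$ has dimension $i-1$.
\end{proof}

\subsection{Intermediate cohomology}
Fix a good line $\ell$ and a flag $\ell=\PP^1\subset\PP^2\subset\cdots\subset\PP^n$. Let $E_j$ and $A_j$ be the restrictions to $\PP^j$ of $E$ and $A=\bigoplus\OO(b_i)$. We run the induction of Elencwajg and Forster \cite{ef}. Since the regularity is known in advance, each step costs only one factor of $\eps$. The case $j=n$ of the next lemma is part (3) of Theorem \ref{Pnthm}.
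\begin{lemma}\label{cohomology}
For $1\leq j\leq n$ and all $m\in\mathbb{Z}$ the following hold.
\begin{enumerate}
\item $h^0(E_j(m))\leq h^0(A_j(m))$ and $h^j(E_j(m))\leq h^j(A_j(m))$.
\item $h^i(E_j(m))\leq3\eps\,(13j\eps)^{j-2}$ for $0<i<j$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the sequences
\begin{gather}
0\to E_{j+1}(m-1)\to E_{j+1}(m)\to E_j(m)\to0.\label{restriction}
\end{gather}
They give $h^0(E_{j+1}(m))\leq\sum_{m'\leq m}h^0(E_j(m'))$, and for $A$ this is an equality. Since $E_1\simeq A_1$, the first inequality in (1) follows by induction. The second follows from the first for $E^*$, by Serre duality.

For $j\geq2$ let $N_j$ be the maximum of $h^i(E_j(m))$ over $0<i<j$ and $m\in\mathbb{Z}$. The bundles $E_2$ and $A_2$ have the same rank and first Chern class. So $\chi(A_2(m))-\chi(E_2(m))=\theta(\ell)$ by Riemann-Roch. Using (1) and $h^1(A_2(m))=0$ we find
$$h^1(E_2(m))=h^0(E_2(m))+h^2(E_2(m))-\chi(E_2(m))\leq\theta(\ell).$$
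Hence $N_2\leq3\eps$.

By Lemma \ref{regularity} and Serre duality, if $0<i<j$ then $H^i(E_j(m))$ vanishes unless $-R_j-i\leq m\leq R_j-i-1$. Therefore
$$\sum_{m\in\mathbb{Z}}h^i(E_j(m))\leq2R_jN_j .$$
From \eqref{restriction} we get
\begin{align*}
h^i(E_{j+1}(m))&\leq h^i(E_{j+1}(m-1))+h^i(E_j(m))\qquad(0<i<j),\\
h^j(E_{j+1}(m-1))&\leq h^j(E_{j+1}(m))+h^{j-1}(E_j(m)).
\end{align*}
The intermediate cohomology of $E_{j+1}(m)$ vanishes for $|m|\gg0$. Summing the first inequality from $-\infty$ and the second from $+\infty$ gives $N_{j+1}\leq2R_jN_j$. Finally, $2R_j\leq(12j+2)\eps\leq13j\eps$ for $j\geq2$, and (2) follows.
\end{proof}

\subsection{Chern class inequality}
It remains to prove part (4). If $\eps<\frac14$, then $t=w=0$ by \eqref{tw}, and $E$ is trivial by Proposition \ref{factorisation}. So assume $4\eps\geq1$.

For $1\leq j\leq k$ put $\chi_j=\chi(E_j(-1))$. For an integer $a$,
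$$h^0(\OO_{\PP^j}(a-1))+h^j(\OO_{\PP^j}(a-1))=\frac{|a(a+1)\cdots(a+j-1)|}{j!}\leq|a|^j\leq|a|^k .$$
Also $\sum|b_i|^k\leq|b|^k\leq(4\eps)^{k/2}\leq(4\eps)^{k-1}$. Lemma \ref{cohomology} therefore gives
\begin{gather}
|\chi_j|\leq(4\eps)^{k-1}+3(k-1)\eps\,(13k\eps)^{k-2}\leq(3k+1)\eps\,(13k\eps)^{k-2}.\label{chibound}
\end{gather}
By Riemann-Roch, $j!\chi_j$ is obtained from the polynomial $x(x+1)\cdots(x+j-1)$ by replacing each $x^l$ with $l!\,\ch_l(E)$. Let $S(k,j)$ be the Stirling numbers of the second kind. From the identity
$$x^k=\sum_{j=1}^k(-1)^{k-j}S(k,j)\,x(x+1)\cdots(x+j-1)$$
we get
$$k!\,\ch_k(E)=\sum_{j=1}^k(-1)^{k-j}S(k,j)\,j!\,\chi_j .$$
The number $S(k,j)j!$ counts the surjections $\{1,\ldots,k\}\to\{1,\ldots,j\}$. So the sum of these numbers is at most $k^k\leq e^kk!$. By \eqref{chibound},
$$|\ch_k(E)|\leq e^2(3k+1)\eps\,(13ek\eps)^{k-2}\leq(36k\eps)^{k-1}.$$
This completes the proof of Theorem \ref{Pnthm}. \qed

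\section{General polarised varieties}\label{generalsection}
We reduce Theorems \ref{mainthm} and \ref{boundedthm} to Theorem \ref{Pnthm} by the standard device of a finite projection (cf.\ \cite[Section 3.3]{hl}). The direct image of a semistable bundle need not be semistable, which is why Theorem \ref{Pnthm} was proved for all bundles.

\subsection{The energy of a direct image}
Fix a finite morphism $\nu:X\to\PP^n$ with $\nu^*\OO(1)=\OO(H)$. It is flat of degree $d=H^n$. If $W$ is a vector bundle on $X$, then $\nu_*W$ is a vector bundle of rank $d\cdot\rk(W)$. With $\tau=\mathrm{td}(X)\,\nu^*\mathrm{td}(\PP^n)^{-1}$, the Grothendieck-Riemann-Roch theorem reads
\begin{gather}
\ch_k(\nu_*W)=[\ch(W)\tau]_k\,H^{n-k}.\label{GRR}
\end{gather}
This also holds for coherent sheaves. In particular, $\mu(\nu_*F)=\mu(F)/d+\mu(\nu_*\OO_X)$ for every non-zero torsion-free $F$.
\begin{lemma}\label{slopes}
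There is a constant $c_0$ such that, for every vector bundle $W$ on $X$,
$$\mu_{\max}(\nu_*W)\leq\frac{\mu_{\max}(W)}{d}+c_0,\qquad\mu_{\min}(\nu_*W)\geq\frac{\mu_{\min}(W)}{d}-c_0 .$$
\end{lemma}
\begin{proof}
Choose $c$ such that $(\nu_*\OO_X)(c)$ is globally generated. Let $F\subset\nu_*W$ be the maximal destabilising subsheaf, and let $F'$ be the image of $\nu^*F\to W$. Then $\nu_*F'$ is a non-zero torsion-free quotient of $F\otimes\nu_*\OO_X$, and hence of a sum of copies of the semistable sheaf $F(-c)$. So
$$\mu(F)-c\leq\mu(\nu_*F')\leq\mu_{\max}(W)/d+\mu(\nu_*\OO_X).$$
This is the first inequality. The second follows from the first and the duality isomorphism $(\nu_*W)^*\simeq\nu_*(W^*\otimes K_X(n+1))$.
\end{proof}
\begin{proposition}\label{energybound}
For each vector bundle $G$ on $X$ there is a constant $C_G$ such that
$$\eps\big(\nu_*(E\otimes G)\big)\leq C_G\,(\delta^+(E)+r)$$
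for every normalised semistable vector bundle $E$ of any rank $r$.
\end{proposition}
\begin{proof}
The class $y=c_1(E)/r$ lies in a fixed compact set, so $\mu(E)$ is bounded. Embed $G$ and $G^*$ in sums of copies of $\OO_X(c)$. Since $E$ and $E^*$ are semistable, the Harder-Narasimhan slopes of $E\otimes G$ lie within $cd$ of $\mu(E)$. By Lemma \ref{slopes}, those of $\nu_*(E\otimes G)$ are bounded independently of $E$. So the term $|\lambda|^2$ in the energy is $O(r)$. Next, $\ch(E)=\kappa(E)e^y$, and \eqref{GRR} gives
$$-\ch_2\big(\nu_*(E\otimes G)\big)=\rk(G)\,\delta(E)-r\,[e^y\ch(G)\tau]_2\,H^{n-2}.$$
The last term is $O(r)$ as well.
\end{proof}

\subsection{Effective boundedness}
\begin{proof}[Proof of Theorem \ref{boundedthm}]
We have $H^i(X,E(m))=H^i(\PP^n,(\nu_*E)(m))$. So (1) and (2) follow from Theorem \ref{Pnthm} and Proposition \ref{energybound} with $G=\OO_X$.

Over $\mathbb{C}$, tensor products and exterior powers of semistable bundles are semistable \cite[Chapter 3]{hl}. Thus $\mathrm{End}(E)$ is semistable. It is normalised because its first Chern class is zero. It has rank $r^2$, and $\delta(\mathrm{End}(E))=2r\delta(E)$. The Zariski tangent space of the moduli space at a stable bundle $E$ is $H^1(X,\mathrm{End}(E))$, so (3) follows from (2).
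\end{proof}

\subsection{Chern class inequalities}
\begin{proof}[Proof of Theorem \ref{mainthm}]
(1) We may assume that $E$ is normalised. The ring $N^*(X)_{\mathbb{R}}$ of cycles modulo numerical equivalence is finite-dimensional, and it is spanned by Chern characters of vector bundles \cite[Examples 15.2.16 and 19.1.4]{fulton}. Fix bundles $G_1,\ldots,G_s$ whose Chern characters form a basis, and write
$$e^{-y}\tau^{-1}=\sum_{j=1}^sa_j(y)\,\ch(G_j),\qquad y\in N^1(X)_{\mathbb{R}}.$$
The $a_j$ are polynomials, so they are bounded on the parallelepiped. Taking $y=c_1(E)/r$ and using \eqref{GRR},
$$\kappa_k(E)H^{n-k}=\sum_{j=1}^sa_j(y)\,\ch_k\big(\nu_*(E\otimes G_j)\big).$$
Now \eqref{mainineq} follows from Theorem \ref{Pnthm}(4) and Proposition \ref{energybound}.

(2) Here $r$ is fixed and $\delta=\delta(E)\geq0$. Let $l_1,\ldots,l_k$ be positive integers, and let $\psi^l$ denote the Adams operations. By Newton's identities, $\psi^{l_1}(E)\cdots\psi^{l_k}(E)\in K(X)$ is a universal integral combination of bundles
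$$W=\Lambda^{a_1}E\otimes\cdots\otimes\Lambda^{a_u}E,\qquad 1\leq a_i\leq r,\quad \textstyle\sum a_i=\sum l_i .$$
All of these have $c_1(W)/\rk(W)=(\sum l_i)c_1(E)/r$. Since $\psi^l$ multiplies $\ch_j$ by $l^j$, the same combination of the classes $\kappa_k(W)$ is equal to
$$\sum_{j_1+\cdots+j_k=k}l_1^{j_1}\cdots l_k^{j_k}\,\kappa_{j_1}(E)\cdots\kappa_{j_k}(E),$$
where $\kappa_0=r$ and $\kappa_1=0$. Let each $l_i$ run through $1,\ldots,k+1$ and interpolate. We see that every monomial of weight $k$, and hence $P(E)$, is a universal linear combination of finitely many classes $\kappa_k(W)$.

Each $W$ is semistable. The class $\kappa_2(W)$ is a symmetric quadratic polynomial in the normalised Chern roots of $E$, whose sum is zero. So it is a universal multiple of $\kappa_2(E)$. Part (1) now gives
$$|P(E)H^{n-k}|\leq C(\delta+1)^{k-1}.$$
If $\delta>0$, then $\delta\geq\frac1{2r}$, and \eqref{allchern} follows.

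Suppose $\delta=0$. By a theorem of Simpson \cite[Theorem 2]{simpson}, a semistable vector bundle with $c_1H^{n-1}=\ch_2H^{n-2}=0$ is an iterated extension of stable bundles with vanishing rational Chern classes. This applies to $E^{\otimes r}\otimes\det(E)^{-1}$, whose Chern character is $\kappa(E)^r$. Hence $\kappa(E)^r=r^r$ in rational cohomology. Therefore $\kappa(E)=r$, and both sides of \eqref{allchern} are zero.
\end{proof}
\begin{remark}
In Proposition \ref{energybound}, semistability is used only to bound the Harder-Narasimhan slopes. Hence Theorem \ref{mainthm}(1) and Theorem \ref{boundedthm}(1),(2) remain true if semistability is weakened to $\mu_{\max}(E)-\mu_{\min}(E)\leq M$, provided $\delta^++r$ is replaced by $\delta^++r(1+M^2)$.
\end{remark}

\section{Special cases}\label{specialcasessection}
Two families of examples mark the limits of our results. We work over $\mathbb{C}$.

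\subsection{Elementary modifications}
We prove Theorem \ref{sharpthm}. Fix a smooth divisor $Y\in|H|$. It is connected of dimension $n-1$. For $m\geq2$ choose sections $s_1,\ldots,s_n\in H^0(Y,\OO_Y(m))$ without common zeros. A general $n$-tuple has this property, and any such tuple is linearly independent. Define $E_m$ by
\begin{gather}
0\to E_m\to\OO_X^{\oplus n}\xrightarrow{(s_1,\ldots,s_n)}\OO_Y(m)\to0.\label{defEm}
\end{gather}
Since $\OO_Y(m)$ has projective dimension one, $E_m$ is a vector bundle. It has rank $n$ and slope $-d/n$.

The sections define a finite surjective morphism $\phi:Y\to\PP^{n-1}$ with $\phi^*\OO(1)=\OO_Y(m)$. The kernel of $\OO_Y^{\oplus n}\to\OO_Y(m)$ is $Q=\phi^*(\Omega^1_{\PP^{n-1}}(1))$, and $Q$ is a quotient of $E_m|_Y$.
\begin{lemma}
The bundle $E_m$ is stable.
\end{lemma}
\begin{proof}
Let $F\subset E_m$ have rank $a$ with $0<a<n$, and let $\bar F$ be its saturation in $\OO_X^{\oplus n}$. Then $\deg F\leq\deg\bar F\leq0$.

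If the map $\bar F\to\OO_Y(m)$ is non-zero, its kernel has degree $\deg\bar F-d$ and contains $F$. So $\mu(F)\leq-d/a<-d/n$.

Suppose that the map is zero. At the generic point of $Y$, the saturated subsheaf $\bar F$ is a subbundle, and its restriction to $Y$ lies in $Q$. Hence $\det\bar F\to\Lambda^a\OO_X^{\oplus n}$ restricts to a non-zero map $\det\bar F|_Y\to\Lambda^aQ$. The bundle $\Omega^a_{\PP^{n-1}}(a)$ is semistable, and in characteristic zero finite pullbacks preserve semistability \cite[Lemma 3.2.2]{hl}. So $\Lambda^aQ$ is semistable with respect to $H|_Y$, of slope $-amd/(n-1)$. Therefore
$$\mu(F)\leq\frac{c_1(\bar F)|_Y\cdot H^{n-2}}{a}\leq-\frac{md}{n-1}<-\frac dn .\qedhere$$
\end{proof}
\begin{proof}[Proof of Theorem \ref{sharpthm}]
By \eqref{defEm}, $\kappa(E_m)=(n-e^{mH}+e^{(m-1)H})e^{H/n}$. For $k\geq2$ this gives
$$\kappa_k(E_m)=\Big(-\frac{m^{k-1}}{(k-1)!}+O(m^{k-2})\Big)H^k,$$
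which proves (1).

On a line in $\PP^{n-1}$, the bundle $\Omega^1(1)$ has $\OO(-1)$ as a direct summand. So on a curve in $Y$ lying over this line, $E_m$ has $\OO(-mH)$ as a quotient. This proves (2).

Put $N=h^0(Y,\OO_Y(m))$, so that $N\sim dm^{n-1}/(n-1)!$. From \eqref{defEm} we get $h^1(E_m)\geq N-n$. Dualising \eqref{defEm} gives
$$0\to\OO_X^{\oplus n}\to E_m^*\to\OO_Y(1-m)\to0 .$$
As $m\geq2$, it follows that $\mathrm{Hom}(E_m,\OO_X)=\mathbb{C}^n$, and the inclusion in \eqref{defEm} is the canonical map $E_m\to\mathrm{Hom}(E_m,\OO_X)^*\otimes\OO_X$. The automorphisms of $\OO_Y(m)$ are scalars, so the isomorphism class of $E_m$ determines the span of $s_1,\ldots,s_n$. Thus the open set of base-point-free subspaces in the Grassmannian $Gr(n,N)$ injects into the moduli space. The latter has dimension at least $n(N-n)$ at $E_m$, which proves (3).
\end{proof}

\subsection{Reflexive sheaves}\label{reflexivesection}
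Let $\Pi\subset\PP^n$ be a hyperplane, and let $Z\subset\Pi$ be a subscheme of codimension at least two in $\Pi$ defined by $N$ forms of degree $m$. Define $F$ by
$$0\to F\to\OO_{\PP^n}^{\oplus N}\to I_{Z/\Pi}(m)\to0 .$$
The only associated point of the quotient is the generic point of $\Pi$, so $F$ is reflexive. Its Harder-Narasimhan slopes are non-positive with sum $-1$, and $\ch_2(F)=\frac12-m$. Hence its energy, defined by the same formula, is at most $m+\frac12$.

On the other hand, if $F$ is $j$-regular with $j\geq1$, then $I_{Z/\Pi}$ is $(m+j-1)$-regular. Take for $Z$ the scheme defined by a homogeneous Mayr-Meyer ideal \cite{mm,bs}, with one extra variable so that the ideal is saturated. As $m\to\infty$, the regularity of $I_{Z/\Pi}$ grows at least like $m^{e_n}$, where $e_n$ grows exponentially with $n$. The same is then true of $F$. Thus Theorem \ref{Pnthm}(2) fails for reflexive sheaves, even if $\eps$ is replaced by any fixed power of $\eps$.

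\end{document}
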